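\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\eps}{\varepsilon}
\title{Isolated singularities of every degree\\ for energy minimizing maps into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
By theorems of Brezis--Coron--Lieb and of Nakajima, the singularities of an energy minimizing map from $\B^n$ to $\Sp^{n-1}$ have degree $\pm1$ when $n=3$ or $4$. We prove that no restriction of this kind survives in high dimensions. For the Euclidean ball and the round sphere:\\
i) if $n\ge9$, every integer is the degree of an isolated singularity of a minimizing map from $\B^n$ to $\Sp^{n-1}$;\\
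ii) if $k+1\le n\le 2k-7$, every element of $\pi_{n-1}(\Sp^k)$ is the class of an isolated singularity of a minimizing map from $\B^n$ to $\Sp^k$.\\
These maps are the unique minimizers for their smooth boundary values, their energies are uniformly bounded, and they all have the same tangent map.
\end{abstract}

\noindent\textbf{Key words}: minimizing map, harmonic map, isolated singularity, degree, equator map, Hardy inequality.

\section{Introduction and statement of results}

A map $u\in H^1(\B^n,\Sp^k)$ from the Euclidean unit ball to the round sphere is \emph{minimizing} if it has the least energy
\[
E(u)=\int_{\B^n}|\nabla u|^2\,dx
\]
among the maps of $H^1(\B^n,\Sp^k)$ with the same boundary values. The basic singular example is $x/|x|:\B^n\to\Sp^{n-1}$. Its minimality is due to J\"ager and Kaul \cite{JK} for $n\ge7$, to Brezis, Coron and Lieb \cite{BCL} for $n=3$, and to Lin \cite{L} for all $n\ge3$. It was extended to the $p$-energy with $p$ an integer by Coron and Gulliver \cite{CG}, to weighted energies by Bourgoin \cite{Bo}, and recently to all $p\in(1,n)$ by S.~Li \cite{SL}.

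The converse question is which other singularities a minimizing map can have. An isolated singular point has a class in $\pi_{n-1}(\Sp^k)$, that of the restriction of $u$ to a small sphere around it. For $k=n-1$ this class is the degree. Brezis, Coron and Lieb proved that for $n=3$ the only nonconstant minimizing tangent map into $\Sp^2$ is $x/|x|$, up to an isometry, so that the degree is always $\pm1$. Nakajima \cite{N} obtained the same conclusion for $n=4$, $k=3$. We refer to \cite{GGZ} for a recent account of this classification problem. For $n\le7$, the regularity theorem of X.~Li \cite{XL} implies that only finitely many degrees occur (see the last remark of the paper).

A few other degrees are easily found in special dimensions. By the Hardy inequality, the cone over a harmonic map $\phi:\Sp^{n-1}\to\Sp^k$ is minimizing if $|\nabla\phi|^2\le(n-2)^2/4$. This applies to Cartan's quadratic self-maps of $\Sp^{13}$ and $\Sp^{25}$, which have degree $\pm2$ (see \cite{EL}). In a fixed dimension, however, such a gradient bound allows only finitely many homotopy classes.

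We show that from dimension $9$ on the degree is subject to no restriction at all.

\begin{theo}\label{t1}
Let $n\ge9$, let $p_1,\dots,p_N$ be distinct points of $\B^n$ lying in a linear subspace of codimension $7$, and let $d_1,\dots,d_N\in\mathbb Z$. There exists a minimizing map $u:\B^n\to\Sp^{n-1}$, smooth on $\overline{\B^n}\setminus\{p_1,\dots,p_N\}$, which has a singularity of degree $d_i$ at $p_i$ for each $i$. The energies of $u$ and of its boundary values are bounded by a constant depending only on $n$.
\end{theo}

In particular the boundary energy controls neither the degrees nor the number of the singular points, in contrast with the three-dimensional theorem of Almgren and Lieb \cite{AL}. The same freedom holds for all the stable homotopy groups of spheres.

\begin{theo}\label{t2}
Suppose that $k+1\le n\le2k-7$. For every $\alpha\in\pi_{n-1}(\Sp^k)$ there exists a minimizing map $u:\B^n\to\Sp^k$, smooth on $\overline{\B^n}\setminus\{0\}$, which has a singularity of class $\alpha$ at $0$.
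\end{theo}

Both statements come from a single theorem. Let $b,\ell\ge1$, $n=7+b$ and $k=6+\ell$. We write $x=(y,z)\in\R^7\times\R^b$ and $r=|y|$. We identify $\R^b$ with $\Sigma=\{r=0\}$, and $\R^\ell$ with $\{0\}\times\R^\ell\subset\R^{k+1}$. The equator map
\[
u_0(y,z)=\Big(\frac y{|y|},0\Big)\in\Sp^k
\]
is singular along all of $\Sigma$. It can be perturbed so that only the zeros of a given polynomial map remain singular.

\begin{theo}\label{t3}
Let $g:\R^b\to\R^\ell$ be a polynomial map. Suppose that its set $Z$ of zeros in $\{|z|\le1\}$ is finite, nonempty and contained in $\{|z|<1\}$. For every $\eta\in(0,1)$ there exists $u\in H^1(\B^n,\Sp^k)$ such that:

(i) $u$ is smooth on $\overline{\B^n}\setminus Z$, and it is the unique minimizer of $E$ with its boundary values;

(ii) for each $p\in Z$, $u(p+\rho\,\cdot)\to u_0$ in $H^1(\B^n)$ as $\rho\to0$, so that $p$ is a singular point;

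(iii) $\big|u(0,z)-g(z)/|g(z)|\big|\le\eta$ for $|z|\le1$, $z\notin Z$, and $u$ is homotopic on $\overline{\B^n}\setminus Z$ to $(y,g(z))/|(y,g(z))|$;

(iv) $|\nabla u|^2\le(6+\eta)r^{-2}$ and $\|u-u_0\|_{H^1(\B^n)}\le\eta$.
\end{theo}

Thus the tangent map does not determine the class of an isolated singularity. For $n=8$, the choice $g(z)=z^2$ gives an isolated singularity of degree $0$. Whether the degrees are bounded in dimension $8$ is left open.

The closest earlier work is that of Sz\'ekelyhidi \cite{Sz}, who constructed area minimizing hypersurfaces with an isolated singularity and a tangent cone of the form $C\times\R$. See \cite{HS,MP} for further minimal submanifolds with cylindrical tangent cones. From \cite{Sz} we take the idea of following a Jacobi field which vanishes to high order at the singular point. The construction there uses gluing, and minimality is obtained from barrier hypersurfaces. To produce topology we need vector valued perturbations, and we proceed differently. We add to $E$ a weighted term which vanishes on sphere valued maps, and we relax the constraint to $|u|\le1$. The new problem is strictly convex. We construct suitable solutions of it, and only then prove that they take their values in the sphere.

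The convex problem is studied in section 2, and its solutions close to $u_0$ in section 3. Theorem \ref{t3} is proved in section 4, and Theorems \ref{t1} and \ref{t2} in section 5.

\section{A convex weighted energy}

We write $B_\rho=B_\rho(0)$ and
\[
\|f\|_{q,\rho}=\rho^{-n/2}\|f\|_{L^2(B_\rho(q))}.
\]
In sections 2 and 3, the constants $c,C>0$ depend only on the dimensions unless a subscript says otherwise. Set $\Lambda=56/9$. Then $6<\Lambda<25/4$ and
\[
|\nabla u_0|^2=6r^{-2},\qquad-\Delta r^{-2}=6r^{-4},\qquad-\Delta r^{-7/3}=\Lambda r^{-2}\,r^{-7/3}.
\]
The functions $r^{-2}$ and $r^{-7/3}$ belong to $H^1_{loc}(\R^n)$. The Hardy inequality in $\R^7$, whose constant is $25/4$, gives for every ball $B$
\begin{equation}\label{hardy}
\int_B\big(|\nabla\varphi|^2-\Lambda r^{-2}|\varphi|^2\big)\ge\frac1{225}\int_B|\nabla\varphi|^2,\qquad\varphi\in H^1_0(B),
\end{equation}
and also $\|f/r\|_{L^2(B)}\le C_B\|f\|_{H^1(B)}$. The set $\Sigma$ has zero capacity. Hence the equations and inequalities below, for functions in $H^1(B)$, need only be checked in $B\setminus\Sigma$, and may then be tested with functions of $H^1_0(B)$.

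\begin{lem}\label{sub}
Let $f\in H^1(B_1)$ satisfy $f\ge0$ and $-\Delta f\le\Lambda r^{-2}f$. Then for $s<1$,
\[
\|\nabla f\|_{L^2(B_s)}+\|r^{7/3}f\|_{L^\infty(B_s)}\le C_s\|f\|_{L^2(B_1)}.
\]
\end{lem}

\begin{proof}
Testing with $\zeta^2f$, where $\zeta$ is a cut-off function, gives
\begin{equation}\label{cacc}
\int\big(|\nabla(\zeta f)|^2-\Lambda r^{-2}|\zeta f|^2\big)\le\int|\nabla\zeta|^2|f|^2,
\end{equation}
and \eqref{hardy} bounds the gradient. The function $F=r^{7/3}f$ lies in the Sobolev space with weight $r^{-14/3}$ and satisfies $\operatorname{div}(r^{-14/3}\nabla F)\ge0$. Since $14/3<7$, this weight is in the Muckenhoupt class $A_2$. The local boundedness of subsolutions for such weights \cite{FKS} gives $\sup_{B_s}F^2\le C_s\int_{B_1}r^{-14/3}F^2=C_s\int_{B_1}f^2$.
\end{proof}

The next lemma carries positivity up to $\Sigma$. Its proof adapts the iteration by which De Silva and Savin \cite{DS} prove the boundary Harnack principle.

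\begin{lem}\label{pos}
There exists $\delta_0>0$ with the following property. If $0\le V\le\Lambda r^{-2}$ and $f\in H^1(B_1)$ satisfies $-\Delta f\ge Vf$ and $\|f-r^{-2}\|_{0,1}\le\delta_0$, then $f\ge1$ a.e.\ in $B_{1/16}$.
\end{lem}

\begin{proof}
The negative part $f^-\ge0$ satisfies $-\Delta f^-\le\Lambda r^{-2}f^-$. For $q\in\Sigma\cap B_{1/2}$ and $\rho\le1/2$, set
\[
A(\rho)=\rho^{-n}\int_{B_{\rho/4}(q)}f^+,\qquad N(\rho)=\|f^-\|_{q,\rho}.
\]
We claim that, for a small constant $\tau>0$, the inequality $N(\rho)\le\tau A(\rho)$ implies
\begin{equation}\label{it}
f\ge0\ \text{ in }B_{\rho/4}(q)\cap\{r>\rho/32\},\qquad N(\rho/4)\le\tau A(\rho/4).
\end{equation}
Rescale so that $q=0$ and $\rho=1$, and write $A=A(1)$. By Lemma \ref{sub}, $f^-\le C_1\tau Ar^{-7/3}$ in $B_{3/4}$. In that ball, $f+C_1\tau Ar^{-7/3}$ is therefore superharmonic and at least $f^+$. The mean value inequality on $B_{1/2}(x)$, for $x\in B_{1/4}$, gives
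\[
f\ge c_1A-C_1\tau Ar^{-7/3}\quad\text{in }B_{1/4}.
\]
For small $\tau$ we get $f\ge c_1A/2$ in $B_{1/4}\cap\{r>1/32\}$, hence $A(1/4)\ge cA$. Moreover $f^-$ vanishes in $B_{1/4}\cap\{r>C\tau^{3/7}\}$, so that
\[
N(1/4)^2\le C\tau^2A^2\int_0^{C\tau^{3/7}}r^{-14/3}r^6\,dr\le C\tau^3A^2.
\]
This proves \eqref{it}.

If $\delta_0$ is small, then $N(1/2)\le\tau A(1/2)$ for all $q$. Thus \eqref{it} holds for all $q$ and all $\rho=4^{-j}/2$, $j\ge0$. The open sets in \eqref{it} cover $B_{1/8}\setminus\Sigma$. So $f$ is non-negative, and hence superharmonic, in $B_{1/8}$. The mean value inequality gives $f\ge64-C\delta_0\ge1$ in $B_{1/16}$.
\end{proof}

Consider now the functional
\[
\int_B\Big(|\nabla u|^2+\frac\Lambda{r^2}(1-|u|^2)\Big)dx,\qquad u\in H^1(B,\R^{k+1}),\quad|u|\le1.
\]
It agrees with the energy on sphere valued maps. By \eqref{hardy} it is strictly convex once the boundary values are fixed. (The use of the Hardy inequality for minimality in dimension at least $7$ goes back to \cite{JK}; see also \cite{INSZ}.) We work with its Euler--Lagrange system. We call $u\in H^1(B,\R^{k+1})$ a \emph{solution} if $|u|\le1$ and, for some measurable function $V$,
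\begin{equation}\label{sol}
-\Delta u=Vu,\qquad0\le V\le\Lambda r^{-2},\qquad V=\Lambda r^{-2}\ \text{ a.e.\ on }\{|u|<1\}.
\end{equation}
The map $u_0$ is a solution. Solutions are preserved by translations along $\Sigma$ and by dilations centered on $\Sigma$.

Away from $\Sigma$, a solution is in $W^{2,t}_{loc}$ for all finite $t$, hence is $C^1$. The function $S=1-|u|^2$ satisfies
\begin{equation}\label{S}
\tfrac12\Delta S=V|u|^2-|\nabla u|^2.
\end{equation}
Since $\Delta S=0$ a.e.\ on $\{S=0\}$, we have $V=|\nabla u|^2$ a.e.\ on $\{|u|=1\}$. A sphere valued solution is thus weakly harmonic. It is also the unique minimizer with its boundary values. Indeed, if $|u+\varphi|=|u|=1$ and $\varphi\in H^1_0$, then $2u\cdot\varphi=-|\varphi|^2$, so
\begin{equation}\label{min}
E(u+\varphi)-E(u)=\int\big(|\nabla\varphi|^2-V|\varphi|^2\big)\ge\frac1{225}\int|\nabla\varphi|^2.
\end{equation}

\begin{lem}\label{dir}
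(i) If $u,u'$ are solutions in $B_1$ with potentials $V,V'$, then for $s<1$,
\[
-\Delta|u-u'|\le\tfrac12(V+V')|u-u'|,\qquad\|\nabla(u-u')\|_{L^2(B_s)}\le C_s\|u-u'\|_{0,1}.
\]
(ii) For each $\phi\in H^1(B_1,\R^{k+1})$ with $|\phi|\le1$, there is a unique solution $u\in\phi+H^1_0$. If $u'$ corresponds to $\phi'$, then $\|u-u'\|_{L^2}\le C\|\phi-\phi'\|_{H^1}$.
\end{lem}

\begin{proof}
(i) For $\varphi=u-u'$ we have
\[
-\varphi\cdot\Delta\varphi=\tfrac12(V+V')|\varphi|^2+\tfrac12(V-V')(|u|^2-|u'|^2).
\]
The last term is non-positive, because $|u|<|u'|$ implies $V=\Lambda r^{-2}\ge V'$, and symmetrically. Kato's inequality gives the first assertion. Multiplying by $\zeta^2$ and integrating gives \eqref{cacc} with $\varphi$ in place of $f$, hence the second.

(ii) For $t>0$ let $\Phi_t(\sigma)=\int_0^\sigma\min(1,\lambda^+/t)\,d\lambda$. Minimize
\[
\int\big(|\nabla u|^2+\Lambda r^{-2}\Phi_t(1-|u|^2)\big)
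\]
in $\phi+H^1_0$. After projection onto the unit ball we have a minimizer with $|u_t|\le1$. It satisfies $-\Delta u_t=V_tu_t$, where $r^2V_t=\Lambda\Phi_t'(1-|u_t|^2)\in[0,\Lambda]$. Along a sequence $t\to0$, $u_t\to u$ weakly in $H^1$ and a.e., and $r^2V_t\to r^2V$ weakly-$*$ in $L^\infty$. Since $r^2V_t\to\Lambda$ a.e.\ on $\{|u|<1\}$, the limit satisfies \eqref{sol}.

Finally, test the inequality of (i) with $\zeta=(|u-u'|-|\phi-\phi'|)^+\in H^1_0$. By \eqref{hardy}, $\|\zeta\|_{H^1}\le C\|\phi-\phi'\|_{H^1}$. This gives the estimate and the uniqueness.
\end{proof}

To show that a solution is sphere valued, we use the nondegeneracy argument of the obstacle problem \cite{Ca}.

\begin{lem}\label{contact}
Let $r_0=r(x_0)>0$ and $0<\theta\le1/2$. Let $u$ be a solution in a neighbourhood of the closed ball $D$ of center $x_0$ and radius $\theta r_0$. If
\[
r^2|\nabla u|^2\le6.1\,|u|^2\quad\text{and}\quad1-|u|^2<\frac{\theta^2}{24n}\quad\text{in }D,
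\]
then $|u(x_0)|=1$.
\end{lem}

\begin{proof}
In $D$ we have $|u|^2\ge0.99$ and $r\le3r_0/2$. By \eqref{S}, on $D\cap\{S>0\}$,
\[
\Delta S\ge2(\Lambda-6.1)|u|^2r^{-2}\ge\frac1{12r_0^2}.
\]
Hence $S-|x-x_0|^2/(24nr_0^2)$ is subharmonic in the interior of this set, and it is non-positive on its boundary. The maximum principle excludes $S(x_0)>0$.
\end{proof}

\section{Solutions close to the equator map}

A map is \emph{equivariant} if it commutes with the action of $O(7)$ on the first seven coordinates of the domain and of the target. Equivalently,
\[
u=v\,u_0+w,\qquad v=v(r,z)\in\R,\quad w=w(r,z)\in\R^\ell.
\]
By uniqueness, a solution with equivariant boundary values is equivariant.

A \emph{Jacobi field} in a ball $B$ centered on $\Sigma$ will mean a map $J=J(r,z)$ in $H^1(B,\R^\ell)$ such that $\Delta J+6r^{-2}J=0$. Every polynomial map $P:\R^b\to\R^\ell$ defines one:
\[
J_P=r^{-2}\sum_{i\ge0}\frac{(-1)^ir^{2i}}{(2i+1)!}\,\Delta^iP(z).
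\]
Given an integer $M\ge2$, let $\mathcal J=\{J_P:\deg P\le M\}$. For $p\in\Sigma$, let $\Pi_{p,\rho}$ be the orthogonal projection of $L^2(B_\rho(p),\R^{k+1})$ onto $\mathcal J$.

\begin{lem}\label{jac}
Let $J$ be a Jacobi field in $B_\rho(p)$ and $0<\rho'\le\rho$. Then $\Pi_pJ:=\Pi_{p,\rho'}J$ does not depend on $\rho'$, and
\begin{align*}
\|J-\Pi_pJ\|_{p,\rho'}&\le(\rho'/\rho)^{M-1}\|J-\Pi_pJ\|_{p,\rho},\\
\|K\|_{p,\rho}&\le(\rho/\rho')^{M-2}\|K\|_{p,\rho'}\qquad\text{for }K\in\mathcal J.
\end{align*}
Moreover $\Pi_pJ_P=J_{P'}$, where $P'$ is the Taylor polynomial of order $M$ of $P$ at $p$.
\end{lem}

\begin{proof}
The function $h=r^2J$ satisfies $h_{rr}+\frac2rh_r+\Delta_zh=0$ for $r>0$. Regard $r$ as the radial variable of $\R^3$. Since $\nabla J$ and $J/r$ are in $L^2(r^6drdz)$, the function $h$ is in $H^1$ of a ball of $\R^3\times\R^b$. It is harmonic outside a set of codimension $3$, hence in the whole ball.

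Expand $h$ at $p$ in homogeneous harmonic polynomials. The term of degree $i$ is a polynomial in $r^2$ and $z$, so it equals $r^2J_{P_i}$, where $P_i$ is its restriction to $r=0$. The map $J\mapsto h$ preserves $L^2$ scalar products up to a constant factor. The $J_{P_i}$ are therefore orthogonal on every ball centered at $p$. As $J_{P_i}$ is homogeneous of degree $i-2$ about $p$, the assertions follow.
\end{proof}

\begin{lem}\label{lin}
Let $u=vu_0+w$ be an equivariant solution in $B_1$. Set $\delta=\|u-u_0\|_{0,1}$ and $m=\min(1,\delta r^{-7/3})$.

(i) For $s<1$ there is $m_s>0$ such that $|u|=1$ in $B_s\cap\{r>0,\ m\le m_s\}$. In $B_s\setminus\Sigma$,
\[
|u-u_0|\le C_sm,\qquad r|\nabla(u-u_0)|\le C_sm^{1/2},\qquad|r^2V-6|\le C_sm^{1/2}\ \text{ a.e.}
\]

(ii) There is a Jacobi field $J$ in $B_{1/2}$ such that
\[
\|1-v\|_{0,1/2}+\|u-u_0-J\|_{0,1/2}\le C\delta^{15/14}.
\]
\end{lem}

\begin{proof}
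We may assume $\delta>0$.

(i) Lemmas \ref{dir} and \ref{sub} give the first bound in $B_{(1+s)/2}$. Let $x_0\in B_s\setminus\Sigma$, $r_0=r(x_0)$, $m_0=m(x_0)$ and $\theta=(1-s)/4$. In $B_{2\theta r_0}(x_0)$ we have $|u-u_0|\le C_sm_0$ and $|\Delta(u-u_0)|\le Cr_0^{-2}$. The interior gradient estimate on balls of radius $\theta r_0m_0^{1/2}$ gives $r_0|\nabla(u-u_0)|\le C_sm_0^{1/2}$ in $B_{\theta r_0}(x_0)$. If $m_0$ is small, Lemma \ref{contact} then yields $|u(x_0)|=1$. The bound on $V$ follows from $V=|\nabla u|^2$ where $m\le m_s$, and from \eqref{sol} elsewhere.

(ii) We have
\begin{equation}\label{m3}
\int_{B_{1/2}}m^3r^{-2}\le C\int_0^\infty\min(1,\delta^3r^{-7})\,r^4\,dr=C\delta^{15/7}.
\end{equation}
Where $|u|=1$, we have $1-v=\frac12|u-u_0|^2$. Hence $|1-v|\le Cm^2$ throughout $B_{1/2}$, and \eqref{m3} gives the bound on $1-v$. Next,
\[
F:=\Delta w+6r^{-2}w=(6r^{-2}-V)w
\]
satisfies $r|F|\le Cm^{3/2}/r$. By \eqref{hardy} and \eqref{m3}, the equation $\Delta\xi+6r^{-2}\xi=F$ has a unique solution in $H^1_0(B_{1/2})$, and $\|\xi\|_{H^1}\le C\|rF\|_{L^2}\le C\delta^{15/14}$. By uniqueness $\xi$ depends only on $(r,z)$. Take $J=w-\xi$.
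\end{proof}

We can now show that a solution which leaves $u_0$ in the direction of the lowest Jacobi field is sphere valued and smooth across $\Sigma$.

\begin{prop}\label{reg}
For every $\eta\in(0,1)$ there exists $\delta>0$ with the following property. Let $u$ be an equivariant solution in $B_1$, and suppose that for some $a\in\R^\ell$,
\[
0<|a|\le\delta,\qquad\|u-u_0-r^{-2}a\|_{0,1}\le\delta|a|.
\]
Then in $B_{1/100}$ the map $u$ is smooth, $|u|=1$ and $r^2|\nabla u|^2\le6$. Moreover $\big|u(0)-a/|a|\big|\le\eta$.
\end{prop}

\begin{proof}
After a rotation of $\R^\ell$ we may fix $e=a/|a|$. It suffices to prove the conclusion, for large $i$, along any sequence of equivariant solutions $u_i$ such that
\[
\varphi_i:=(u_i-u_0)/t_i\to r^{-2}e\ \text{ in }L^2(B_1),\qquad t_i\to0^+.
\]
On each compact subset of $B_1\setminus\Sigma$, Lemma \ref{lin} shows that for large $i$ we have $|u_i|=1$, with $\nabla u_i$ uniformly bounded. There,
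\[
-\Delta\varphi_i=|\nabla u_i|^2\varphi_i+\big(\nabla(u_i+u_0)\cdot\nabla\varphi_i\big)u_0.
\]
This is a linear system with bounded coefficients. By elliptic estimates, $\varphi_i\to r^{-2}e$ in $C^1_{loc}(B_1\setminus\Sigma)$.

Let $X$ be one of the vector fields $x\cdot\nabla,\partial_{z_1},\dots,\partial_{z_b}$. For any solution $u$ we claim that
\begin{equation}\label{X}
|Xu|\in H^1_{loc}(B_1),\qquad-\Delta|Xu|\le V|Xu|.
\end{equation}
Indeed, the composition $u^t$ of $u$ with the flow of $X$ is a solution. Its potential satisfies $r^2V^t\to r^2V$ in $L^2_{loc}$ as $t\to0$. The functions $|u^t-u|/|t|$ converge to $|Xu|$ in $L^2_{loc}$, and they are bounded in $H^1_{loc}$ by Lemma \ref{dir}(i). Passing to the limit in the differential inequality of that lemma gives \eqref{X}.

Since $Xu_0=0$, we have $Xu_i=t_iX\varphi_i$. By Lemma \ref{dir}(i), $X\varphi_i$ is bounded in $L^2(B_{3/4})$. By \eqref{X} and Lemma \ref{sub}, $|X\varphi_i|\le Cr^{-7/3}$ in $B_{1/2}$. Dominated convergence now gives
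\[
t_i^{-1}|x\cdot\nabla u_i|\to2r^{-2},\qquad t_i^{-1}|\partial_{z_j}u_i|\to0\qquad\text{in }L^2(B_{1/2}).
\]

We drop the index $i$ from $u_i=vu_0+w$. Set $f=w\cdot e$, $w^\perp=w-fe$ and $A=10b/\eta$. By \eqref{sol}, \eqref{X} and Kato's inequality, each of the functions
\[
f-A|w^\perp|,\qquad f-A|\partial_{z_j}u|,\qquad2.2f-|x\cdot\nabla u|
\]
is a supersolution of $-\Delta-V$. After division by $t_i$, each converges in $L^2(B_{1/2})$ to a positive multiple of $r^{-2}$. By Lemma \ref{pos}, for large $i$ they are all at least $ct_i$ in $B_{1/32}$. In this ball we thus have
\[
f\ge ct_i,\qquad|\nabla_zu|\le0.1f,\qquad r|\partial_ru|\le|x\cdot\nabla u|+|\nabla_zu|\le2.3f,
\]
and consequently
\[
r^2|\nabla u|^2=6v^2+r^2|\partial_ru|^2+r^2|\nabla_zu|^2\le6v^2+5.3f^2\le6|u|^2.
\]

The right-hand side of \eqref{S} vanishes a.e.\ on $\{|u|=1\}$. By the last inequality it is non-negative on the rest of $B_{1/32}$. So $S$ is subharmonic in $B_{1/32}$. Since $0\le S\le2|u-u_0|$, it tends to $0$ uniformly in $B_{1/64}$ as $i\to\infty$. Lemma \ref{contact}, with $\theta=1/2$, gives $|u|=1$ in $B_{1/100}\setminus\Sigma$ for large $i$.

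Thus $u$ is weakly harmonic in $B_{1/100}$. As $u\cdot e\ge ct_i>0$, its image lies in a geodesic ball of radius less than $\pi/2$. Such a map is smooth, by the theorem of Hildebrandt, Kaul and Widman \cite{HKW}. Finally $u(0)\in\R^\ell$ by equivariance. Since $f(0)>0$ and $|w^\perp(0)|\le1/A$, we get $|u(0)-e|\le\sqrt2/A\le\eta$.
\end{proof}

\section{Proof of theorem \ref{t3}}

In this section the constants may also depend on $g$. Choose $s\in(1,5/4)$ such that $g$ has no zero in $\{1\le|z|\le s\}$, and let $d(z)=\operatorname{dist}(z,Z)$. By the \L ojasiewicz inequality \cite[\S2.6]{BCR}, there is an integer $L\ge1$ such that $|g|\ge cd^L$ on $\{|z|\le s\}$. Set
\[
\nu=14(nL+1),\qquad\mu=\nu+nL+\tfrac12,\qquad M=\mu+\tfrac32,
\]
so that $\nu<\mu<\frac{15}{14}\nu$. Consider the polynomial map
\[
G(z)=g(z)\prod_{p\in Z}|z-p|^{\nu+2}.
\]
The polynomial $r^2J_G$ vanishes to order at least $\nu+2$ at each $p\in Z$. For $|z|\le s$, $p\in Z$ and $R\le10$ we have
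\begin{equation}\label{G}
c\,d(z)^{\nu+2+L}\le|G(z)|\le C\,d(z)^{\nu+2},\qquad\|J_G\|_{p,R}\le CR^\nu.
\end{equation}

We first construct solutions which agree with $u_0+\eps J_G$ to order $\mu$ at the points of $Z$. As in the work of Caffarelli, Hardt and Simon \cite{CHS}, this requires adjusting finitely many modes of the boundary values. We do so by a truncated Lyapunov--Perron argument.

\begin{prop}\label{constr}
For small $\eps>0$ there is an equivariant solution $u=vu_0+w$ in $B_8$, with $v\ge0$, such that $\psi=\eps^{-1}(u-u_0)-J_G$ satisfies
\begin{equation}\label{psi}
\|\psi\|_{L^2(B_R(p)\cap B_4)}\le\omega(\eps)R^{\mu+n/2}\qquad\text{for all }p\in Z,\ R>0,
\end{equation}
where $\omega(\eps)\to0$ as $\eps\to0$.
\end{prop}

\begin{proof}
\emph{Step 1: a family of solutions.} Taylor polynomials at finitely many points can be prescribed arbitrarily. So there is a finite-dimensional space $\mathcal P$ of polynomial maps on which
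\[
T:Q\mapsto(\Pi_pJ_Q)_{p\in Z}\in\mathcal J^Z
\]
is an isomorphism. Fix a norm on $\mathcal P$. For $Q$ in its closed unit ball, put $J=J_{G+Q}$ and
\[
\phi=\frac{u_0+\eps J}{\sqrt{1+\eps^2|J|^2}}.
\]
In $B_8$ we have $|\phi-u_0|+r|\nabla(\phi-u_0)|\le C\eps r^{-2}$, and $r^{-3}\in L^2(B_8)$. By dominated convergence, $\phi\in H^1(B_8)$ depends continuously on $Q$, and $\eps^{-1}(\phi-u_0)\to J$ in $H^1(B_8)$ as $\eps\to0$. This limit and the following ones are uniform in $Q$.

Let $u=vu_0+w$ be the solution with the boundary values of $\phi$. By Lemma \ref{dir}, $u\in L^2(B_8)$ depends continuously on $Q$, and $\|u-u_0\|_{L^2}\le C\eps$. Its first component $vy_1/r$ solves $-\Delta f=Vf$ and is non-negative on the boundary of $B_8\cap\{y_1>0\}$. Testing with its negative part in this half-ball and using \eqref{hardy}, we get $v\ge0$.

By Lemma \ref{lin}(i), $r^2V\to6$ in $L^\infty_{loc}(B_8\setminus\Sigma)$. The map $\xi=w/\eps-J$ satisfies
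\[
-\Delta\xi-V\xi=(V-6r^{-2})J,
\]
and $r(V-6r^{-2})J\to0$ in $L^2(B_8)$ by dominated convergence. The trace of $\xi$ is that of a map tending to $0$ in $H^1$. By \eqref{hardy}, $\xi\to0$ in $H^1(B_8)$. Lemma \ref{lin}(ii) gives $\|1-v\|_{L^2(B_4)}\le C\eps^{15/14}$. Hence, with $\psi=\eps^{-1}(u-u_0)-J_G$,
\begin{equation}\label{top}
\|\psi-J_Q\|_{L^2(B_4)}\to0.
\end{equation}

\emph{Step 2: the choice of $Q$.} Fix $p\in Z$, and write $\|\cdot\|_j=\|\cdot\|_{p,2^{-j}}$ and $K_j=\Pi_{p,2^{-j}}\psi$. Let $D_j$ be the image of $K_{j+1}-K_j$ under the radial retraction of $\mathcal J$ onto the ball $\{\|K\|_j\le\eps^{1/28}2^{-\mu j}\}$. Since $M-2=\mu-\frac12$, Lemma \ref{jac} gives
\begin{equation}\label{tail}
\sum_{i\ge j}\|D_i\|_j\le\eps^{1/28}2^{-\mu j}\sum_{i\ge j}2^{-(i-j)/2}\le4\eps^{1/28}2^{-\mu j}.
\end{equation}
The series in
\[
\Psi_p(Q)=K_1+\sum_{i\ge1}D_i
\]
therefore converges uniformly, and $\Psi=(\Psi_p)_{p\in Z}$ is continuous. By \eqref{top} and \eqref{tail}, $\Psi\to T$ uniformly as $\eps\to0$. For small $\eps$, Brouwer's theorem applied to $Q\mapsto Q-T^{-1}\Psi(Q)$ gives $Q_\eps$ with $\Psi(Q_\eps)=0$, and $Q_\eps\to0$. From now on $Q=Q_\eps$. By \eqref{top}, $\|\psi\|_{L^2(B_4)}\to0$.

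\emph{Step 3: the decay.} Fix $p\in Z$ and set
\[
\alpha_j=2^{\mu j}\|\psi\|_j,\qquad\beta_j=2^{\mu j}\|\psi-K_j\|_j,\qquad\omega_0=\alpha_0+\alpha_1+\eps^{1/28}.
\]
Then $\omega_0\to0$, and we assume $5\omega_0\le1$. We prove by induction on $j\ge1$ that
\begin{equation}\label{ind}
D_i=K_{i+1}-K_i\ \ (1\le i<j),\qquad\beta_j\le\omega_0,\qquad\alpha_i\le5\omega_0\ \ (0\le i\le j).
\end{equation}
This is clear for $j=1$. Suppose that it holds for some $j$. By \eqref{G} and $\alpha_{j-1}\le1$, we have $\|u-u_0\|_{j-1}\le C\eps2^{-\nu j}$. Apply Lemma \ref{lin}(ii) in $B_{2^{1-j}}(p)$. Since $\frac{15}{14}\nu>\mu$, we obtain a Jacobi field $J'$ in $B_{2^{-j}}(p)$ with
\[
\|\psi-J'\|_j\le C\eps^{1/14}2^{-\mu j}.
\]
Here and below $C$ is independent of $j$ and $\eps$. Let $K=\Pi_pJ'$. Projections do not increase norms, so
\[
\|K_j-K\|_j+\|K_{j+1}-K\|_{j+1}\le C\eps^{1/14}2^{-\mu j}.
\]
By Lemma \ref{jac}, $\|K_{j+1}-K_j\|_j\le C\eps^{1/14}2^{-\mu j}$. For small $\eps$ this gives $D_j=K_{j+1}-K_j$. Next, since $M-1=\mu+\frac12$,
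\begin{align*}
\|\psi-K_{j+1}\|_{j+1}&\le\|\psi-J'\|_{j+1}+2^{-\mu-1/2}\|J'-K\|_j,\\
\|J'-K\|_j&\le\|J'-\psi\|_j+\|\psi-K_j\|_j.
\end{align*}
Hence $\beta_{j+1}\le2^{-1/2}\beta_j+C\eps^{1/14}\le\omega_0$ for small $\eps$. Finally, $\Psi_p(Q)=0$ now reads $K_{j+1}=-\sum_{i\ge j+1}D_i$. By \eqref{tail},
\[
\alpha_{j+1}\le\beta_{j+1}+4\eps^{1/28}\le5\omega_0.
\]
This proves \eqref{ind}. Estimate \eqref{psi} follows from it for $R\le1$, and from $\|\psi\|_{L^2(B_4)}\to0$ for $R>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $u$ be the solution of Proposition \ref{constr}, and let $\delta$ be given by Proposition \ref{reg}. For $q\in\Sigma\cap B_s$ set
\[
\rho(q)=\theta\,d(q)^{L+1},
\]
where $\theta\le3^{-L-1}$ is chosen below. Since $d(q)<3$, we have $\rho(q)\le\min(1,d(q))$. We write $d=d(q)$ and $\rho=\rho(q)$, and denote by $p$ a point of $Z$ nearest to $q$.

\emph{Near $\Sigma\setminus Z$.} Let $q\notin Z$ and $a=\eps\rho^{-2}G(q)$. By \eqref{G},
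\[
c\,\eps d^{\nu+L}\le|a|\le C\eps\theta^{-2}d^{\nu-2L}\le C_\theta\eps.
\]
The ball $B_\rho(q)$ lies in $B_{2d}(p)\cap B_4$, and on it $|\nabla(r^2J_G)|\le Cd^{\nu+1}$. By \eqref{G} and \eqref{psi},
\begin{align*}
\eps\|J_G-r^{-2}G(q)\|_{q,\rho}&\le C\eps\rho^{-2}\,\rho\,d^{\nu+1}\le C\theta|a|,\\
\eps\|\psi\|_{q,\rho}&\le C_\theta\,\eps\,\omega(\eps)\,d^{\mu-nL/2}\le C_\theta\,\omega(\eps)|a|,
\end{align*}
where we used $\mu-nL/2\ge\nu+L$. Fix $\theta$ so that $C\theta\le\delta/2$. For all small $\eps$, independently of $q$, the map $u(q+\rho\,\cdot)$ satisfies the hypotheses of Proposition \ref{reg}. So in $B_{\rho/100}(q)$ the map $u$ is smooth, $|u|=1$ and $r^2|\nabla u|^2\le6$. Moreover $\big|u(q)-g(q)/|g(q)|\big|\le\eta$.

\emph{The remaining points.} Let $x=(y,q)\in B_s$ with $r=|y|>0$ and $r\ge\rho(q)/100$. Here $q\in Z$ is allowed. Set $R=d+2r\le5$. Considering the cases $d\le r$ and $d>r$, we see that $r\ge c_\theta R^{L+1}$. Since $B_{2r}(q)\subset B_R(p)\cap B_4$, \eqref{G} and \eqref{psi} give
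\[
\|u-u_0\|_{q,2r}\le C\eps R^\nu(R/r)^{n/2}\le C_\theta\,\eps R^{\nu-nL/2}\le C_\theta\,\eps.
\]
Apply Lemma \ref{lin}(i) in $B_{2r}(q)$. For all small $\eps$, independently of $x$, it gives $|u(x)|=1$ and $r^2|\nabla u(x)|^2\le6+\eta$.

\emph{Conclusion.} The two cases cover $B_s\setminus Z$. Hence $u$ is a sphere valued solution in $B_s$. It is smooth near $\Sigma\setminus Z$. Away from $\Sigma$ it is a $C^1$ harmonic map, hence smooth. With \eqref{min}, this proves (i).

For $p\in Z$ and $R\le1$ we have $\|u-u_0\|_{p,R}\le C\eps R^\nu$, and Lemma \ref{dir}(i) gives (ii). The same lemma gives $\|u-u_0\|_{H^1(\B^n)}\le C\eps$, which completes (iv).

Finally, $u(x)$ is never a negative multiple of $(y,g(z))$ on $\overline{\B^n}\setminus Z$. For $y\ne0$ this follows from $v\ge0$, and for $y=0$ from $\big|u-g/|g|\big|\le\eta<1$. The normalized linear homotopy then proves (iii).
\end{proof}

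\section{Proof of theorems \ref{t1} and \ref{t2}}

Let $p\in Z$, say $p=0$, and let $\rho$ be small. On $\partial B_\rho$ the maps
\[
(y,z)\mapsto\Big(y,\ (|z|/\rho)^t\,g\big((\rho/|z|)^tz\big)\Big),\qquad0\le t\le1,
\]
extended by $(y,0)$ where $z=0$, form a homotopy without zeros. By Theorem \ref{t3}(iii), the class of the singularity of $u$ at $p$ is therefore the sevenfold suspension of the \emph{local class} of $g$ at $p$, that is, of the class of $g/|g|$ on a small sphere around $p$ in $\R^b$.

\begin{proof}[Proof of Theorem \ref{t1}]
Take $b=\ell=n-7\ge2$, and write $z=(\zeta,z')\in\mathbb C\times\R^{b-2}$. After a rotation, the points $p_i=(\zeta_i,z_i')$ lie in $\Sigma$ and the $\zeta_i$ are distinct. Choose a real polynomial map $I$ with $I(\zeta_i)=z_i'$. Let $P_i(\zeta)$ be $(\zeta-\zeta_i)^{d_i}$ if $d_i>0$, $(\bar\zeta-\bar\zeta_i)^{-d_i}$ if $d_i<0$, and $|\zeta-\zeta_i|^2$ if $d_i=0$. The map
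\[
g(z)=\Big(\prod_iP_i(\zeta),\ z'-I(\zeta)\Big)
\]
vanishes exactly at the $p_i$, with local degrees $d_i$. Apply Theorem \ref{t3}. The energy bounds follow from (iv), since $r^{-2}$ is integrable on $\B^n$ and on $\partial\B^n$.
\end{proof}

For Theorem \ref{t2} we need polynomial maps with a given local class. We use the Nash--Tognoli theorem \cite{T}: \emph{every closed smooth $j$-dimensional submanifold of $\R^{2j+1}$ is isotopic to a nonsingular real algebraic subset}. The algebraic cone below is in the spirit of Akbulut and King \cite{AK}.

\begin{lem}\label{alg}
Let $j\ge0$. Every $\gamma\in\pi_{2j+1}(\Sp^{j+1})$ is the local class of a polynomial map $g:\R^{2j+2}\to\R^{j+2}$ with an isolated zero at $0$.
\end{lem}

\begin{proof}
If $\gamma=0$, take $g(z)=(0,|z|^2)$. Otherwise, by the Pontryagin construction \cite{M}, $\gamma$ is represented by a closed $j$-dimensional submanifold $Y\subset\R^{2j+1}$ with a frame $\vartheta_1,\dots,\vartheta_{j+1}$ of its conormal bundle. We may suppose that $Y$ is a nonsingular algebraic set.

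Let $F_1,\dots,F_N$ generate the ideal of $Y$. Their differentials span the conormal bundle, so $\vartheta_i=\sum_l\lambda_{il}\,dF_l$ with $\lambda_{il}$ continuous on $Y$. Approximate the $\lambda_{il}$ uniformly on $Y$ by polynomials $\tilde\lambda_{il}$, and set $P_i=\sum_l\tilde\lambda_{il}F_l$. Then $P=(P_1,\dots,P_{j+1})$ vanishes on $Y$, and the $dP_i$ form a frame homotopic to the given one.

In particular $Y$ is open in $P^{-1}(0)$, so $Y'=P^{-1}(0)\setminus Y$ is closed and semialgebraic. A continuous semialgebraic function on such a set has polynomial growth \cite[Proposition 2.6.2]{BCR}. Applying this to $1/\sum F_l^2$, we find a polynomial
\[
\chi(\xi)=C(1+|\xi|^2)^{N'}\sum_lF_l(\xi)^2
\]
with $\chi=0$ on $Y$ and $\chi\ge2$ on $Y'$. Let $D$ be an even integer larger than the degrees of $P$ and $\chi$. Define the polynomial map $g=(g',g'')$ on $\R^{2j+1}\times\R$ by
\[
g'(z,t)=t^DP(z/t),\qquad g''(z,t)=t^D\big(\chi(z/t)-t\big)+|z|^{2D}.
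\]
Then $g(0)=0$. Let $(z,t)\ne0$ be close to $0$, with $g'(z,t)=0$. If $t=0$, or if $z/t\in Y'$, then $g''>0$. If $\xi=z/t\in Y$, then $g''=t^D(-t+t^D|\xi|^{2D})$, which has the sign of $-t$ because $Y$ is bounded. So the zero at $0$ is isolated.

On a small sphere around $0$, the preimage of the south pole under $g/|g|$ is thus $\{t>0,\ z/t\in Y\}$. In the coordinate $\xi=z/t$ on the upper hemisphere, this preimage is $Y$. Near $Y$, the map $g'/|g''|$ is the product of $P(\xi)$ by a positive function. Hence the south pole is a regular value and the induced frame is homotopic to the given one. The local class is therefore $\pm\gamma$, and a reflection of the domain corrects the sign if necessary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $j=n-k-1\ge0$. The hypothesis reads $k\ge j+8$. By the Freudenthal theorem, $\alpha\in\pi_{k+j}(\Sp^k)$ is an iterated suspension of some $\gamma\in\pi_{2j+1}(\Sp^{j+1})$. Let $g$ be given by Lemma \ref{alg}. After a dilation, $0$ is its only zero in the closed unit ball. Apply Theorem \ref{t3} to
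\[
\R^{k-j-8}\times\R^{2j+2}\ni(z',z)\mapsto(z',g(z)),
\]
for which $b=n-7$ and $\ell=k-6$. The class of the resulting singularity is $\alpha$.
\end{proof}

\begin{rem}
In Lemma \ref{alg}, the dimensions were used only to make $Y$ algebraic. Banecki \cite{Ba} has recently shown that every closed smooth submanifold of $\R^N$ is isotopic to a nonsingular algebraic subset of the same $\R^N$. With his theorem, the same proof realizes every sevenfold suspension in $\pi_{n-1}(\Sp^k)$, for all $n>k\ge8$.
\end{rem}

\begin{rem}
Theorem \ref{t1} fails for $3\le n\le7$. In these dimensions the singular set of a minimizing map into $\Sp^{n-1}$ has dimension $0$, by \cite{SU} for $n=3$ and by \cite{XL} for $4\le n\le7$. Minimizing tangent maps are therefore smooth away from $0$. They form a compact subset of $H^1(\B^n)$ by \cite{HL}. By the small energy regularity theorem \cite{SU}, their restrictions to $\partial\B^n$ form a compact subset of $C^1$, and an isolated singularity has the degree of its tangent map. Hence only finitely many degrees occur.
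\end{rem}

\end{document}
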